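\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newcommand{\ddbar}{\overline\partial}
\newcommand{\ol}{\overline}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\DeclareMathOperator{\STr}{STr}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\Ric}{Ric}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{ass}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title[CR analytic torsion and the Monge--Amp\`ere equation]
{Analytic torsion on strongly pseudoconvex CR manifolds and the complex Monge--Amp\`ere equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
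The asymptotics of the analytic torsion for high powers of a CR line bundle have been known only under a spectral gap assumption. We remove this assumption in the strongly pseudoconvex case and find a different order of growth. Let $X$ be a compact embeddable strongly pseudoconvex CR manifold of dimension $2n+1$, $n\geq1$, and let $L$ be a line bundle which extends holomorphically to the Stein filling, with an arbitrary smooth Hermitian metric on $X$. We prove that the logarithm of the torsion with values in $L^k$, divided by $k^{n+2}$, converges. The limit is the relative Monge--Amp\`ere energy of the plurisubharmonic and the plurisuperharmonic solutions of the homogeneous Monge--Amp\`ere equation which have the given metric as boundary value. We also prove that the Kohn Laplacian has exponentially small positive eigenvalues unless the metric has a flat extension to the filling. In dimension three we compute the exact exponential rate of the first positive eigenvalue, and we show that the limit of the torsion vanishes only in the flat case.
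\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $(X,T^{1,0}X)$ be a compact CR manifold of dimension $2n+1$ with non-degenerate Levi form, let $(L,h^L)$ be a Hermitian CR line bundle over $X$, and let $\Box_{b,L^k}$ be the Kohn Laplacian with values in $L^k$. This operator is not hypoelliptic and its kernel may have infinite dimension. Nevertheless, answering a question of Bismut, Hsiao, Huang and Shao \cite{HHS} extended the holomorphic torsion of Ray and Singer \cite{RS73} to this setting. When $\Box_{b,L^k}$ has closed range, their torsion is $\exp(-\frac12\theta'_{b,L^k}(0))$, where
\begin{equation}\label{e-theta}
\theta_{b,L^k}(z)=-\STr\big[N\,\Box_{b,L^k}^{-z}\,\Pi^\perp\big],
\end{equation}
$N$ is the number operator and $\Pi^\perp$ projects onto $(\operatorname{Ker}\Box_{b,L^k})^\perp$.

The behavior as $k\to\infty$ is a central question for any such invariant. For a positive line bundle on a compact complex manifold it was found by Bismut and Vasserot \cite{BV89}, whose formula is the analytic input of the arithmetic Hilbert--Samuel theorem; the full expansion is due to Finski \cite{Fi18}. Hsiao and Huang \cite{HH} treated the Fourier components of the torsion on CR manifolds with circle action. For the whole Kohn--Rossi complex, \cite{HHS} gives a formula of the type
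\begin{equation}\label{e-BV}
\theta'_{b,L^k}(0)=c_0k^{n+1}\log k+c_1k^{n+1}+o(k^{n+1}).
\end{equation}
It is conditional: among other things, the positive spectrum must be bounded below independently of $k$, and dimension three is excluded. The condition is verified in \cite{HHS} for a line bundle on a Sasakian manifold whose curvature equals the Levi form. Related gap conditions appear in the semi-classical theory of the Szeg\H{o} kernel \cite{Hs18}.

In complex geometry a spectral gap comes from positivity. On a strongly pseudoconvex CR manifold, the curvature seen at a given transversal frequency is that of $L$ plus a real multiple of the Levi form, and all multiples occur. So it passes from negative to positive definite, whatever $h^L$ is. On compact complex manifolds, curvature which changes sign produces exponentially small eigenvalues. Berman and Boucksom \cite[Theorem C]{BB10} computed the leading term of the torsion for an arbitrary metric on an ample bundle, and Berman \cite{Be11} interpreted it as a tunnelling effect. Hitrik, Sj\"ostrand and Vogel \cite{HSV} counted the exponentially small eigenvalues on Riemann surfaces.

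In this paper we show that tunnelling is the rule on strongly pseudoconvex CR manifolds, and we compute its contribution to the torsion. In general this contribution is larger than \eqref{e-BV}. It is determined by a nonlinear boundary value problem in the domain bounded by $X$.

\subsection{Main results}

We work under the following assumption.

\begin{ass}\label{a-main}
$X$ is the smooth strongly pseudoconvex boundary of a relatively compact domain $\Omega$ in a normal Stein space $V$ of dimension $n+1\geq2$, whose singular points are finite in number and lie in $\Omega$. The bundle $L$ is a holomorphic line bundle on $V$, and $h^L=e^{-\phi}$ is any smooth Hermitian metric on $L|_X$.
\end{ass}

Every compact connected embeddable strongly pseudoconvex CR manifold is such a boundary \cite{HL75,Oh84,He86}. Embeddability is automatic for $n\geq2$ \cite{BdM75}, and for $n=1$ it is equivalent to the closed range of $\ddbar_b$ \cite{Ko85,Ko86}. The trivial bundle with an arbitrary weight is always allowed. We fix any Hermitian metric on $T^{1,0}X$ and any smooth volume form on $X$.

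Put $dd^c=\frac{i}{2\pi}\partial\ddbar$ and write psh for plurisubharmonic. With $w$ running over the continuous weights on $L|_{\ol\Omega}$, let
\begin{equation}\label{e-uv}
\begin{split}
u&=\sup\{w;\ w\text{ is psh in }\Omega,\ w\leq\phi\text{ on }X\},\\
v&=\inf\{w;\ -w\text{ is psh in }\Omega,\ w\geq\phi\text{ on }X\}.
\end{split}
\end{equation}
These weights are continuous, $u\leq v$, and they solve the Dirichlet problem
\[
(dd^cu)^{n+1}=(dd^cv)^{n+1}=0\ \text{ in }\Omega,\qquad u=v=\phi\ \text{ on }X
\]
(Lemma \ref{l-env}). Put $\Delta=\max_{\ol\Omega}(v-u)$. Thus $\Delta=0$ if and only if $h^L$ extends continuously to a flat metric on $L|_\Omega$. Our first main theorem is the following.

\begin{theorem}[cf. Theorem \ref{t-torsion}]\label{t-A}
Under Assumption \ref{a-main},
\begin{equation}\label{e-main}
\lim_{k\to\infty}\frac{\theta'_{b,L^k}(0)}{k^{n+2}}
=\frac1{(n+2)!}\sum_{q=1}^n(-1)^{q-1}\int_\Omega(v-u)\,(dd^cu)^{n+1-q}\wedge(-dd^cv)^q .
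\end{equation}
\end{theorem}

The products are taken in the sense of Bedford and Taylor on the regular part of $\Omega$. The limit does not depend on the metric and the volume form chosen on $X$. On $S^{2n+1}$ with the weight $\phi=|z_0|^2$ it equals $(-1)^{n-1}n!/((n+2)!)^2$, so the order $k^{n+2}$ occurs in every dimension.

For $1\leq q\leq n$, let $\lambda_{q,1}\leq\lambda_{q,2}\leq\cdots$ be the eigenvalues of $\Box_{b,L^k}$ on $\ddbar_b$-exact $(0,q)$-forms. They make up the positive spectrum. Put $\ell^X_{q,j}=\log^+(1/\lambda_{q,j})$. Our second main theorem decides when there can be a spectral gap.

\begin{theorem}[cf. Theorem \ref{t-gap}]\label{t-B}
Under Assumption \ref{a-main},
\begin{equation}\label{e-gap}
\limsup_{k\to\infty}\frac1k\max_{1\leq q\leq n}\ell^X_{q,1}\ \leq\ \Delta\ \leq\ \liminf_{k\to\infty}\frac1k\sum_{q=1}^n\ell^X_{q,1}.
\end{equation}
In particular, the positive spectrum of $\Box_{b,L^k}$ has a lower bound $e^{-o(k)}$ if and only if $h^L$ extends to a flat metric on $L|_\Omega$.
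\end{theorem}

So under Assumption \ref{a-main} the gap condition behind \eqref{e-BV} can hold only in the flat case. In dimension three we have $\theta'_{b,L^k}(0)=-\log\det{}'\Box^{(0)}_{b,L^k}$, and both results take a simple form.

\begin{corollary}\label{c-three}
Let $n=1$. Then
\[
\lim_{k\to\infty}\frac{\log\det{}'\Box^{(0)}_{b,L^k}}{k^3}=-\frac1{12}\int_\Omega(v-u)\big(dd^c(u-v)\big)^2.
\]
If $h^L$ has no flat extension, this limit is strictly negative, and the first positive eigenvalue of $\Box^{(0)}_{b,L^k}$ is $e^{-k\Delta+o(k)}$.
\end{corollary}

The proofs rest on a comparison between the boundary and the interior which holds eigenvalue by eigenvalue. Let $M$ be the resolution of $\Omega$ chosen in Subsection \ref{s-model}; thus $M=\Omega$ if $\Omega$ is smooth. Define $\ell^M_{q,j}(v)$ as above from the $\ddbar$-Neumann Laplacian of $L^k$ on $M$ with the metric $e^{-kv}$.

\begin{theorem}[cf. Theorem \ref{t-comp}]\label{t-C}
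For $1\leq q\leq n$ we have
\[
\sup_j|\ell^X_{q,j}-\ell^M_{q,j}(v)|=o(k).
\]
Moreover $\ell^M_{n+1,1}(v)=o(k)$.
\end{theorem}

To deduce Theorem \ref{t-A}, we place $M$ in a projective manifold and extend $v$ by a psh weight outside $M$. This does not change the exponentially small eigenvalues, and the psh envelope of the extended weight equals $u$ on $M$. The theorem of Berman and Boucksom on volumes of balls of holomorphic sections \cite[Theorem A]{BB10} then gives the alternating sum of the $\ell_{q,j}$. A separate argument on $X$ shows that the rest of the spectrum contributes $o(k^{n+2})$.

\begin{remark}
The hypothesis that $L$ extends to $V$ cannot be dropped. Without it the torsion can grow arbitrarily fast along a subsequence (Example \ref{x-liouville}). We do not treat Levi forms of mixed signature, nor terms of lower order.
\end{remark}

Section \ref{s-prelim} contains notation, the projective model and the $L^2$ estimates. In Section \ref{s-uniform} we prove estimates on $X$ which are uniform in $k$, and we reduce the torsion to the small eigenvalues. Theorems \ref{t-C} and \ref{t-B} are proved in Section \ref{s-small}. Section \ref{s-torsion} contains the proofs of Theorem \ref{t-A} and Corollary \ref{c-three}, and the examples.

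\section{Preliminaries}\label{s-prelim}

\subsection{Standard notations}

The integer $k$ is always large, and $C$ denotes constants independent of $k$. We use additive notation for weights. A weight $\psi$ on $L$ gives the weight $k\psi$ on $L^k$, with pointwise norm $|s|^2_{k\psi}=|s|^2e^{-k\psi}$ and $L^2$ norm $\norm{\cdot}_{k\psi}$. The operators $\ddbar$ and $\ddbar_b$ have their maximal domains in $L^2$, and \emph{exact} means exact in $L^2$. On a smoothly bounded domain, forms smooth up to the boundary are dense in $\Dom\ddbar$ for the graph norm, by Friedrichs' lemma.

For an exact form $f$ in any of these complexes, let $[f]$ be the least norm of a primitive of $f$. For $q,j\geq1$ put
\begin{equation}\label{e-minmax}
s_{q,j}=\sup_{\dim E=j}\ \min_{0\neq f\in E}\frac{[f]}{\norm f},\qquad \ell_{q,j}=2\log^+s_{q,j},
\end{equation}
where $E$ runs over spaces of exact $(0,q)$-forms. If the Laplacian has eigenvalues $0<\lambda_{q,1}\leq\lambda_{q,2}\leq\cdots$ on exact $(0,q)$-forms, then $[f]^2=(\Box^{-1}f\,|\,f)$, so $s_{q,j}=\lambda_{q,j}^{-1/2}$. Changing the weight on $L$ by at most $\eps$ changes each $\ell_{q,j}$ by at most $2\eps k$.

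\begin{lemma}\label{l-transfer}
Let $E$ be a $j$-dimensional space of exact $(0,q)$-forms on which $[f]\geq s\norm f$. Let $R$ be a linear map from $E$ to the exact $(0,q)$-forms of a second complex, with numbers $s'_{q,j}$. If $\Gamma\geq1$ and
\[
\norm{Rf}\leq\Gamma\norm f,\qquad [f]\leq\Gamma\big([Rf]+\norm f\big)\qquad(f\in E),
\]
then $s\leq\Gamma^2(1+s'_{q,j})$.
\end{lemma}

\begin{proof}
We may assume $s>\Gamma$. Then $[Rf]\geq(s/\Gamma-1)\norm f$. So $R$ is injective and $s'_{q,j}\geq(s/\Gamma-1)/\Gamma$.
\end{proof}

\subsection{Kohn Laplacian}

Write $D_k=\ddbar_b+\ddbar_b^*$ and $\Box_k=\Box_{b,L^k}=D_k^2$. Smooth forms are a core for every power of $D_k$ \cite{Ch73}. The scalar operator $\ddbar_b$ has closed range in every degree \cite{Ko86}. The same holds with values in $L^k$, since $L^k$ is a holomorphic direct summand of a trivial bundle near $\ol\Omega$. The positive spectrum is discrete; this also follows from \eqref{e-count1} below. Each $\lambda_{q,j}$ occurs once in degree $q$ and once in degree $q-1$, so \eqref{e-theta} becomes
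\begin{equation}\label{e-theta2}
\theta_{b,L^k}(z)=\sum_{q=1}^n(-1)^{q-1}\sum_j\lambda_{q,j}^{-z}.
\end{equation}
By \cite{HHS} the continuation of this function is holomorphic at $0$. Our proofs do not use that fact: we show that it is meromorphic near $0$, and $\theta'_{b,L^k}(0)$ may be read as the coefficient of $z$ in its Laurent series. For an interval $I$, let $\mathcal N_k I$ be the number of pairs $(q,j)$ with $\lambda_{q,j}\in I$. Put
\[
S^X_k=\sum_{q=1}^n(-1)^{q-1}\sum_j\ell^X_{q,j}.
\]
The Sobolev norms $\norm{\cdot}_m$ on $X$ are defined with connections $\nabla$ induced by a fixed unitary connection on $L$.

\subsection{A projective model}\label{s-model}

Let $\rho$ be a smooth strictly psh function near $\ol\Omega$ with $\Omega=\{\rho<0\}$ and $d\rho\neq0$ on $X$. Extend $\phi$ to a smooth weight $\tilde\phi$, and choose $A>0$ so that $A\rho\pm\tilde\phi$ are strictly psh near $\ol\Omega$. We use two algebraization theorems.
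\begin{itemize}
\item[(a)] A compact subset of a reduced Stein space with isolated singularities has a neighborhood biholomorphic to an open subset of an affine algebraic variety \cite{Le95}.
\item[(b)] Given a holomorphic vector bundle on a Stein manifold, every relatively compact Runge open subset is biholomorphic to a Runge open subset of an affine algebraic manifold, in such a way that the bundle becomes the restriction of an algebraic one \cite[Theorem 1.8]{DLS94}.
\end{itemize}

\begin{proposition}\label{p-model}
A neighborhood of $\ol\Omega$ in $V$ can be identified with an open subset of a normal projective variety $W$, smooth outside $\Omega$, so that $L$ extends to an ample line bundle on $W$ with a smooth strictly psh weight $\psi_0$ equal to $\tilde\phi+A\rho$ near $\ol\Omega$.
\end{proposition}

\begin{proof}
Put $K=\ol\Omega$. After shrinking $V$, the set $K$ is $\mathcal O(V)$-convex, and by (a) $V$ is open in an affine variety $V_1\subset\mathbb C^m$. By Siu's theorem \cite{Si76}, $V=O\cap V_1$ with $O\subset\mathbb C^m$ open and Stein. We take $O$ so small that $L$ extends to $O$ topologically, hence holomorphically by Oka's principle. The set $K$ is $\mathcal O(O)$-convex. By (b) there is a biholomorphism $\iota$ from a Runge open subset $O'$ of an affine manifold onto a neighborhood of $K$ in $O$, such that $\iota^*L$ is algebraic.

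Approximate $\iota$ by a regular map $p$ from that affine manifold to $\mathbb C^m$. If the approximation is close, $p$ maps a Runge neighborhood $O''\Subset O'$ of $\iota^{-1}(K)$ biholomorphically onto a neighborhood of $K$ in $O$. Also $p$ and $\iota$ are homotopic as maps $O''\to O$, so $p^*L\simeq\iota^*L$ on $O''$. We identify $K$ with its preimage under $p|_{O''}$ and let $V_2$ be the irreducible component of $p^{-1}(V_1)$ containing it. Now $K$ is polynomially convex in $V_2$, and $L$ extends algebraically to $V_2$.

Let $W$ be obtained from the projective closure of $V_2$ by resolving the singularities outside $\Omega$. Then $L$ extends to $W$. A high power of $\mathcal O(1)$, twisted by an exceptional divisor, is ample on $W$ and trivial near $K$. Tensoring with its powers we make $L$ ample. Let $\psi'$ be a smooth strictly psh weight on $L$.

Choose small neighborhoods $U_1\Subset U_2$ of $K$, with $\tilde\phi+A\rho$ strictly psh on $U_2$. By polynomial convexity, some power of $\mathcal O(1)$ has a smooth psh weight $\psi''=\log\sum|P_i|^2$, with polynomials $P_i$, which is strictly psh on $U_2$, less than $-1$ on $K$, and greater than $1$ outside $U_1$. Let $\psi'''$ be a regularized maximum of $\psi''$ and $0$, and let $\chi\in\mathcal C^\infty_c(U_2)$ equal $1$ near $\ol U_1$. For a large integer $m'$, the weight
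\[
\psi_0=\chi(\tilde\phi+A\rho)+(1-\chi)\psi'+m'\psi'''
\]
on the corresponding twist of $L$ has the required properties.
\end{proof}

Let $\pi:Y\to W$ be a resolution by blow-ups over the singular points. Let $Z$ be its exceptional set, $M=\pi^{-1}(\Omega)$, and $\omega$ a K\"ahler form on $Y$. We omit $\pi^*$ from the notation. The bundle $L$ is big on $Y$. There is an effective divisor supported on $Z$ whose negative is $\pi$-ample. Let $G\leq0$ be a large multiple of the logarithm of a suitable norm of its canonical section. Then $G$ is smooth off $Z$, and
\begin{equation}\label{e-G}
dd^c(k\psi_0+G)\geq\omega\pm\Ric\ \text{ on }Y,\qquad dd^cG'\geq\omega\pm\Ric\ \text{ on }M.
\end{equation}
Here $\Ric$ is the Chern form of $K_Y^{-1}$, and $G'=G+A'\rho$ with $A'$ large. If $V$ is smooth, then $Z=\emptyset$ and $G=0$.

We also need a smooth barrier from above. Near each singular point, in a local frame and a local embedding with coordinates $z$, replace $A\rho-\tilde\phi$ by a regularized maximum of $A\rho-\tilde\phi+\eps\chi\log|z|^2$ and a very negative constant. Here $\chi$ is a cutoff with small support and $\eps$ is small. Call the resulting psh weight $-v_0$. Then $v_0$ is constant near the singular points in local frames, $v_0>\psi_0$ in $\Omega$, and $v_0-\psi_0=-2A\rho$ near $X$. Extend $r=v_0-\psi_0$ to a smooth function on $Y$ which is negative outside $\ol M$.

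If $w$ is a continuous weight on $L|_{\ol\Omega}$ with $w=\phi$ on $X$, let $\hat w$ be equal to $w$ on $\Omega$ and to $\psi_0$ elsewhere. For example, $\hat v_0=\psi_0+\max(r,0)$.

\subsection{Envelopes and energy}

For a continuous weight $\psi$ on $L\to Y$, let $P\psi$ be the largest psh weight below $\psi$. It is bounded, and $\sup|P\psi-P\psi'|\leq\sup|\psi-\psi'|$. Since $W$ is normal, psh weights on $Y$ are the pull-backs of psh weights on $W$ \cite{De85}.

\begin{lemma}\label{l-env}
The weights $u$ and $-v$ are continuous on $\ol\Omega$ and psh in $\Omega$, with zero Monge--Amp\`ere measure, and $\psi_0\leq u\leq v\leq v_0$. We have $P\hat v=\hat u$. Finally, $\hat v-\psi_0$ is a difference of two continuous quasi-psh functions on $Y$.
\end{lemma}

\begin{proof}
A psh weight on an ample bundle over a projective variety is a decreasing limit of smooth psh weights \cite[Corollary C]{CGZ13}. Let $\varphi_j\downarrow P\hat v_0$ be such a sequence on $W$. By Dini's lemma $\varphi_j-\eps_j\leq\hat v_0$ with $\eps_j\to0$. So $\varphi_j-\eps_j\leq P\hat v_0\leq\varphi_j$, and $P\hat v_0$ is continuous. It lies between $\psi_0$ and $\hat v_0$, so it is a competitor for $u$ in \eqref{e-uv}.

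Conversely, any competitor $w$ satisfies $w\leq v_0$ by the maximum principle, and $\max(w,\psi_0)$, extended by $\psi_0$, is psh on $W$. Hence $P\hat v_0=\hat u$. Thus $u$ is continuous and psh. It is maximal, so $(dd^cu)^{n+1}=0$ \cite{BT76}. The same argument for $(L^{-1},-\phi)$ treats $v$. We have $u\leq v$ by the maximum principle and $v\leq v_0$ by definition. From $\hat u\leq\hat v\leq\hat v_0$ we get $P\hat v=\hat u$.

Put $f_1=\max(-r,0)$. Let $f_2=\psi_0-v$ on $M$ and $f_2=-r$ elsewhere. On $M$ the function $\psi_0-v$ is psh and at least $-r$, with equality on $X$. So $f_2$ is quasi-psh by the gluing lemma, and $\hat v-\psi_0=f_1-f_2$.
\end{proof}

For weights which differ from $\psi_0$ by differences of bounded quasi-psh functions, put
\begin{equation}\label{e-energy}
\mathcal E(\psi,\psi')=\frac1{n+2}\sum_{q=0}^{n+1}\int_Y(\psi-\psi')(dd^c\psi)^{n+1-q}\wedge(dd^c\psi')^q.
\end{equation}
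The products are defined by multilinearity. They do not charge $Z$, and they are weakly continuous under uniform convergence of $C\omega$-psh potentials \cite{BT76,BT82}. Integration by parts gives $\mathcal E(\psi,\psi')+\mathcal E(\psi',\psi'')=\mathcal E(\psi,\psi'')$.

\begin{lemma}\label{l-max}
Let $t$ be a holomorphic section over $M$ of $L^k$ or of $K_Y\otimes L^{-k}$, and let $\varphi=u$ or $\varphi=-v$ respectively. For small $\delta>0$,
\[
\int_M|t|^2_{k\varphi}\leq C_\delta e^{2\delta k}\int_{\{-2\delta<\rho<0\}}|t|^2_{k\varphi}.
\]
\end{lemma}

\begin{proof}
Normalize the last integral to be $1$. The mean value inequality on balls where $\varphi$ oscillates by at most $\delta$ gives $|t|^2_{k\varphi}\leq e^{kc}$ on $\{\rho=-\delta\}$, with $e^{kc}=C_\delta e^{\delta k}$. By \eqref{e-G}, $\varphi'=k^{-1}(\log|t|^2+G')-c$ is a psh weight on $L^{\pm1}$, where $K_Y$ carries the metric induced by $\omega$. It equals $-\infty$ on $Z$, and $\varphi'\leq\varphi$ on $\{\rho=-\delta\}$. Replacing $\varphi$ by $\max(\varphi,\varphi')$ on $\{\rho<-\delta\}$ gives a competitor in \eqref{e-uv}. So $\varphi'\leq\varphi$ there. This proves the estimate outside any fixed neighborhood of $Z$.

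Choose neighborhoods $U'\Subset U$ of $Z$ such that, in a local frame of $L$, $\varphi$ oscillates by at most $\delta$ on each component of $U$. For holomorphic functions or sections of $K_Y$ on $U$ we have $\int_{U'}|t|^2\leq C\int_{U\setminus U'}|t|^2$, by Montel's theorem and the identity theorem. The lemma follows.
\end{proof}

\subsection{$L^2$ estimates}

We use the H\"ormander--Demailly theorem \cite{Ho65,De82} in the following form. It applies on $Y$ and on $M$, which are weakly pseudoconvex K\"ahler manifolds.
\begin{itemize}
\item[(H)] If a line bundle has a possibly singular metric whose Chern current plus $\Ric$ is at least $\omega$, then every closed $L^2$ form $f$ of type $(0,q)$, $q\geq1$, has a primitive of norm at most $C\norm f$. The constant is universal.
\end{itemize}
By \eqref{e-G}, (H) applies to $L^k$ with the weight $k\psi_0+G$.

\begin{lemma}\label{l-L2}
Let $\varphi$ be a continuous weight on $L^{\pm1}|_{\ol\Omega}$ which is psh in $\Omega$, and let $\mathcal K=\mathcal O_Y$ or $K_Y$. On $M$, with the weight $k\varphi$, every exact form $f$ with values in $\mathcal K\otimes L^{\pm k}$ satisfies $[f]\leq\Lambda_k\norm f$, where $\Lambda_k=e^{o(k)}$. If $\varphi$ is constant near the singular points in local frames, then $\Lambda_k=O(1)$. If $\mathcal K=K_Y$, every closed $L^2$ form of type $(0,q)$, $q\geq1$, is exact.
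\end{lemma}

\begin{proof}
Let $U$ be the preimage of small disjoint balls around the singular points, on which $L$ is trivial and $\varphi$ oscillates by at most $\delta$. It is strongly pseudoconvex. So $\ddbar$ has closed range in $L^2(U,\mathcal K)$, and its cohomology in degree $q\geq1$ is $H^q(U,\mathcal K)$ \cite{Ho65,FK72}. For $\mathcal K=K_Y$ this group vanishes by the Grauert--Riemenschneider theorem \cite{GR70}.

Thus if $f$ is exact, or if $f$ is closed and $\mathcal K=K_Y$, then $f=\ddbar a$ on $U$ with $\norm a_{k\varphi}\leq C_\delta e^{\delta k}\norm f_{k\varphi}$. Let $\chi\in\mathcal C^\infty_c(U)$ equal $1$ near $Z$. The closed form $f-\ddbar(\chi a)$ vanishes on a fixed neighborhood of $Z$, and $G'$ is bounded outside that neighborhood. Apply (H) with the weight $k\varphi+G'\leq k\varphi$. We get $[f]\leq C_\delta e^{\delta k}\norm f$ for every $\delta>0$. In the locally constant case we can take $\delta=0$.
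\end{proof}

From now on $w$ is one of $v$, $v_0$, $\psi_0$. Norms on $M$ and $Y$ refer to $\pm kw$ and $\pm k\hat w$ unless another weight is indicated. We write $s^M_{q,j}(w)$, $s^Y_{q,j}(\hat w)$, and similarly $\ell^M_{q,j}$, $\ell^Y_{q,j}$, for the numbers \eqref{e-minmax} of $L^k$. For $w=v$ or $v_0$, the number $\Lambda_k\geq1$ is the constant of Lemma \ref{l-L2} for $\varphi=-w$ and $\mathcal K=K_Y$. It is bounded for $w=v_0$. A \emph{dual form of degree $p$} is an $L^{-k}$-valued $(n+1,p)$-form.

\begin{lemma}\label{l-dual}
Let $w=v$ or $v_0$, and $1\leq q\leq n$. Suppose that $h\in L^2_{(0,q)}(M,L^k)$ satisfies $\int_Mh\wedge\ddbar\gamma=0$ for all dual forms $\gamma$ of degree $n-q$ which are smooth on $\ol M$. Then $h$ is exact and $[h]\leq C\Lambda_k\norm h$.
\end{lemma}

\begin{proof}
By density and Lemma \ref{l-L2}, $h$ annihilates all closed dual forms of degree $n+1-q\geq1$. A dual form $\eta\in\Dom\ddbar$ of this degree is the sum of a closed form and a form of norm at most $\Lambda_k\Vert\ddbar\eta\Vert$. So $|\int_Mh\wedge\eta|\leq C\Lambda_k\norm h\,\Vert\ddbar\eta\Vert$. The Riesz theorem gives $b$ with $\norm b\leq C\Lambda_k\norm h$ and $\int_Mh\wedge\eta=(-1)^q\int_Mb\wedge\ddbar\eta$ for all $\eta$. Then $\ddbar b=h$.
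\end{proof}

\begin{lemma}\label{l-cut}
Let $w=v$, $v_0$ or $\psi_0$, and $1\leq q\leq n+1$.
\begin{itemize}
\item[(i)] If $f\in L^2_{(0,q)}(Y,L^k)$ is closed, and exact on $M$, then it is exact on $Y$ and $[f]_Y\leq Ck([f]_M+\norm f_Y)$.
\item[(ii)] $|\ell^Y_{q,j}(\hat w)-\ell^M_{q,j}(w)|\leq C\log k$ for all $j$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose $\chi_k\in\mathcal C^\infty_c(M)$ with $0\leq\chi_k\leq1$, $\chi_k=1$ on $\{\rho\leq-2/k\}$ and $|d\chi_k|\leq Ck$. We have $k\psi_0+G\leq k\hat w$ everywhere. Outside $\{\rho<-2/k\}$ these weights differ by $O(1)$, because $\psi_0\leq w\leq v_0$.

For (i), let $a$ be the minimal primitive of $f$ on $M$. The closed form $f-\ddbar(\chi_ka)$ vanishes on $\{\rho<-2/k\}$. Apply (H) to it on $Y$ with the weight $k\psi_0+G$.

By (i) and Lemma \ref{l-transfer}, applied to restriction, $s^Y_{q,j}\leq Ck^2(1+s^M_{q,j})$. Conversely, let $f$ be exact on $M$. Let $\beta$ be the minimal solution on $Y$ of $\ddbar\beta=\ddbar\chi_k\wedge f$ for the weight $k\psi_0+G$; thus $\beta=0$ if $q=n+1$. By (H), $\norm\beta_{k\psi_0+G}\leq Ck\norm f$. The form $Rf=\chi_kf-\beta$ is closed on $Y$ and $\norm{Rf}\leq Ck\norm f$. On $M$ the closed form $f-Rf=(1-\chi_k)f+\beta$ has norm at most $Ck\norm f$ for the weight $k\psi_0+G$. By (H) it has a primitive with the same bound. Hence $Rf$ is exact on $M$, so on $Y$ by (i), and $[f]_M\leq[Rf]_Y+Ck\norm f$. Lemma \ref{l-transfer} gives $s^M_{q,j}\leq Ck^2(1+s^Y_{q,j})$.
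\end{proof}

\section{Uniform estimates for the Kohn Laplacian with values in $L^k$}\label{s-uniform}

In this section we show that, apart from a counting term, only the small eigenvalues contribute to the torsion at order $k^{n+2}$. We use the scaling of \cite{HM12} and the microlocal method of Kohn \cite{Ko85}.

\subsection{Scaling}

For $p\in X$, choose coordinates $x=(x',x_{2n+1})$ centered at $p$, with $dx_{2n+1}=0$ on $T^{1,0}_pX$, and an orthonormal frame $Z_1,\ldots,Z_n$ of $T^{1,0}X$. In a unitary frame of $L$ the Cauchy--Riemann operator of $L^k$ is $\ddbar_b+k\alpha\wedge$, with $\ddbar_b\alpha=0$. Multiplying the frame by a unimodular function, we arrange $\alpha(p)=0$. These choices can be made smoothly in $p$ on each of finitely many closed balls covering $X$.

We identify forms with their coefficients in these frames. Let $\delta_\eps x=(\eps x',\eps^2x_{2n+1})$. The vector fields $\eps\delta_\eps^*Z_j$, the functions $\eps^{-1}\alpha(\ol Z_j)\circ\delta_\eps$ and the density $\eps^{-2n-2}\delta_\eps^*dv_X$ extend smoothly to $\eps=0$. So $\delta_\eps$ transforms $\eps D_k$ into an operator $D_\sigma=d_\sigma+d_\sigma^*$ on the unit ball $\mathbb B$ whose coefficients depend smoothly on
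\[
\sigma=(p,\eps,\kappa),\qquad\kappa=k\eps^2.
\]
We let $\sigma$ run over the compact set where $0\leq\eps\leq\eps_0$ and $0\leq\kappa\leq1$. For every such $\sigma$ we have $d_\sigma^2=0$. Up to a term of order zero, $d_\sigma$ is the operator $\ddbar_b$ of a strongly pseudoconvex CR structure. Put $\Box_\sigma=D_\sigma^2$.

\begin{lemma}\label{l-local}
Let $B'\Subset B\subset\mathbb B$ be balls. For every $s$ there are $m$ and $C$, independent of $\sigma$, such that all smooth $(0,q)$-forms satisfy
\[
\norm{\Box_\sigma a}_{H^s(B')}\leq C\sum_{i=0}^m\norm{\Box_\sigma^ia}_{L^2(B)}.
\]
If $1\leq q\leq n-1$, the same bound holds for $\norm a_{H^s(B')}$.
\end{lemma}

\begin{proof}
We drop $\sigma$ and write $Z_j$ for the scaled fields and $X_l$ for their real and imaginary parts. Let $T=\pm i\partial/\partial x_{2n+1}$, with the sign for which $[Z_j,\ol Z_l]=\mathcal L_{jl}T$ modulo the $X_l$ with $\mathcal L>0$. Modulo operators of the form $\sum A_lX_l+A_0$,
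\[
\Box\equiv\sum\ol Z_j^*\ol Z_j+\mathcal L^{(q)}T,\qquad
\sum Z_j^*Z_j\equiv\sum\ol Z_j^*\ol Z_j+(\operatorname{tr}\mathcal L)T.
\]
The eigenvalues of the Hermitian matrix $\mathcal L^{(q)}$ are the sums of $q$ eigenvalues of $\mathcal L$. So, for $0<t<1$,
\[
\Box\equiv(1-t)\sum\ol Z_j^*\ol Z_j+t\sum Z_j^*Z_j+(\mathcal L^{(q)}-t\operatorname{tr}\mathcal L)T.
\]
Let $\Gamma^\pm$ be the cones where the symbol of $\pm T$ exceeds $c|\xi|$. For small $c$, $\Box$ is uniformly elliptic outside them. The last term has a positive elliptic symbol in $\Gamma^+$ if $q\geq1$ and $t$ is small, and in $\Gamma^-$ if $q\leq n-1$ and $t$ is close to $1$.

Let $Q,Q'$ be scalar pseudodifferential operators of order $0$, compactly supported in $B$ and microsupported in such a cone, with $Q'=I$ near the microsupport of $Q$. Let $Q_s$ be $Q$ followed by a properly supported elliptic operator of order $s$. Then $[\Box,Q_s]=\sum X_lQ_{s,l}+Q_{s,0}$ with $Q_{s,l}$ of order $s$. Apply G\aa rding's inequality to $\operatorname{Re}(\Box Q_sa\,|\,Q_sa)$, and absorb the terms containing $X_lQ_sa$ into the two sums of squares. This gives
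\[
\norm{Qa}_{H^{s+1/2}}\leq C\big(\norm{Q'\Box a}_{H^s}+\norm{Q'a}_{H^s}+\norm a_{L^2(B)}\big),
\]
uniformly in $\sigma$. The same holds in the elliptic region. By induction on $2s\in\mathbb N$, $\norm{Qa}_{H^s}\leq C\sum_{i\leq2s}\Vert\Box^ia\Vert_{L^2(B)}$.

It remains to estimate $\Box a$ in $\Gamma^+$ for $q=0$, and in $\Gamma^-$ for $q=n$. For $q=0$, write $\Box a=d^*(da)$ and apply the last bound to the $(0,1)$-form $da$ on a slightly smaller ball. On that ball, integration by parts with a cutoff gives
\[
\Vert\Box^ida\Vert=\Vert d\Box^ia\Vert\leq C\big(\Vert\Box^{i+1}a\Vert_{L^2(B)}+\Vert\Box^ia\Vert_{L^2(B)}\big).
\]
For $q=n$ use $d^*a$ in the same way.
\end{proof}

\begin{lemma}\label{l-sob}
For $0<\delta\leq1$ there are $m$ and $C_\delta$ with the following property. Let $\nu\geq k$ and $0<\mu\leq\nu$. If a $(0,q)$-form $a\in\bigcap_i\Dom\Box_k^i$ has spectral support in $[\mu,\infty)$, then $a$ is smooth and
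\[
\sup_X\big(|a|+\nu^{-1}|\nabla a|\big)\leq C_\delta\,\nu^{\frac{n+1}2}(\nu/\mu)^\delta\big(\norm a+\norm{(\Box_k/\nu)^ma}\big).
\]
If $1\leq q\leq n-1$, the factor $(\nu/\mu)^\delta$ can be omitted.
\end{lemma}

\begin{proof}
Write $a=(\Box_k/\nu)a'$ with $\norm{a'}\leq(\nu/\mu)\norm a$, and scale with $\eps=\nu^{-1/2}$. Lemma \ref{l-local} applies to $a'$ by the core property. With $I=\nu^{\frac{n+1}2}(\norm a+\norm{(\Box_k/\nu)^ma})$, the scaled form $a$ has norm at most $C_s(\nu/\mu)I$ in $H^s(B')$, and at most $CI$ in $L^2(B')$. For $s$ large, interpolation and the Sobolev inequality bound its $\mathcal C^1$ norm by $C_\delta(\nu/\mu)^\delta I$. Now undo the scaling. For $1\leq q\leq n-1$ apply Lemma \ref{l-local} to $a$ itself.
\end{proof}

A space of sections on which $\sup|a|^2\leq K\norm a^2$ has dimension at most $CK$. Hence
\begin{equation}\label{e-count1}
\mathcal N_k[\mu,\nu]\leq C_\delta\,\nu^{n+1}(\nu/\mu)^\delta\qquad(\nu\geq k,\ 0<\mu\leq\nu,\ \delta>0).
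\end{equation}
If $n\geq2$, each $\lambda_{q,j}$ occurs in some degree between $1$ and $n-1$. So
\begin{equation}\label{e-count2}
\mathcal N_k(0,k]\leq Ck^{n+1}\qquad(n\geq2).
\end{equation}

\subsection{Reduction to the small eigenvalues}

\begin{proposition}\label{p-reduce}
The function $\theta_{b,L^k}$ continues meromorphically to a neighborhood of $0$, and
\[
\theta'_{b,L^k}(0)=S^X_k+O\big(k^{n+1}\log^2k+\mathcal N_k(0,k]\log k\big).
\]
\end{proposition}

\begin{proof}
Let $F(\xi)=\xi^2F_0(\xi)$, where $F_0\geq0$ is a nonzero even Schwartz function whose Fourier transform has small support. Put
\[
\Theta_k(\eps)=-\STr[NF(\eps D_k)]=\sum_{q,j}(-1)^{q-1}F\big(\eps\sqrt{\lambda_{q,j}}\big).
\]
We claim that there is $\mathcal A\in\mathcal C^\infty([0,\eps_0]\times[0,1])$ with
\begin{equation}\label{e-smooth}
\Theta_k(\eps)=\eps^{-2n-2}\mathcal A(\eps,k\eps^2)\qquad(0<\eps\leq k^{-1/2}).
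\end{equation}

Let $\tilde D_\sigma=\chi D_\sigma\chi$, where $\chi\in\mathcal C^\infty_c(\mathbb B)$ equals $1$ on $\frac34\mathbb B$. We regard it as a symmetric operator on a torus containing $\mathbb B$. Let $K_\sigma(x,y)$ be the kernel of $F(\tilde D_\sigma)$. The speed of propagation is bounded uniformly in $\sigma$. So the kernel of $F(\eps D_k)$ at $(p,p)$ is $\eps^{-2n-2}K_\sigma(0,0)$, provided the support of $\hat F_0$ is small enough.

By Lemma \ref{l-local}, applied to $a=F_0(\tilde D_\sigma)f$, the operator $F(\tilde D_\sigma)$ is uniformly bounded from $L^2$ to every $H^s(\frac12\mathbb B)$. So all $x$-derivatives of $K_\sigma$ are bounded in $L^2$ near $(0,0)$. By self-adjointness so are all $y$-derivatives. Hence $K_\sigma$ is bounded in $\mathcal C^\infty$ near $(0,0)$, uniformly in $\sigma$.

On the other hand, the energy estimates for symmetric hyperbolic systems and Duhamel's formula show that each $\sigma$-derivative of $e^{it\tilde D_\sigma}$, $|t|\leq1$, is uniformly bounded from some $H^s$ to $L^2$. So each $\sigma$-derivative of $K_\sigma$ is bounded in some Sobolev space of negative order. Cut off $K_\sigma$ near $(0,0)$ and take its Fourier coefficients in $(x,y)$. They decay rapidly in $\mathcal C^0_\sigma$ and grow polynomially in each $\mathcal C^m_\sigma$. By interpolation they decay rapidly in each $\mathcal C^m_\sigma$. Thus $K_\sigma(0,0)$ is smooth in $\sigma$. Integration over $p$ gives \eqref{e-smooth}.

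Put
\[
\mathcal M(z)=\int_0^\infty F(\xi)\xi^{2z-1}d\xi,\qquad
R(z,y)=\frac1{\mathcal M(z)}\int_y^\infty F(\xi)\xi^{2z-1}d\xi.
\]
The function $\mathcal M$ is holomorphic for $\operatorname{Re}z>-1$, and $\mathcal M(0)>0$. For $\operatorname{Re}z>n+1$ we have $\mathcal M(z)\theta_{b,L^k}(z)=\int_0^\infty\Theta_k(\eps)\eps^{2z-1}d\eps$, by \eqref{e-theta2} and \eqref{e-count1}. Splitting at $\eps=k^{-1/2}$ gives
\[
\begin{split}
\theta_{b,L^k}(z)={}&\frac{k^{n+1-z}}{\mathcal M(z)}\int_0^1\mathcal A(k^{-1/2}y,y^2)\,y^{2z-2n-3}dy\\
&+\sum_{q,j}(-1)^{q-1}\lambda_{q,j}^{-z}R\Big(z,\sqrt{\lambda_{q,j}/k}\Big).
\end{split}
\]
The functions $y\mapsto\mathcal A(k^{-1/2}y,y^2)$ are bounded in $\mathcal C^\infty[0,1]$. By Taylor's formula the integral continues meromorphically, and its product with $z$ is holomorphic and bounded on $|z|\leq\frac14$, uniformly in $k$. So the coefficient of $z$ in the first term is $O(k^{n+1}\log^2k)$.

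The sum is holomorphic near $0$. We have $R(0,y)=1+O(y^2)$, and $R(0,y)$ and $\partial_zR(0,y)$ are bounded and rapidly decreasing. So the derivative at $0$ of $\lambda^{-z}R(z,\sqrt{\lambda/k})$ is $\log^+(1/\lambda)+O(\log k)$ for $\lambda\leq k$, and $O((k/\lambda)^{n+2}\log k)$ for $\lambda>k$. By \eqref{e-count1} on dyadic intervals, the terms with $\lambda>k$ add up to $O(k^{n+1}\log k)$.
\end{proof}

\section{The asymptotics of the small eigenvalues}\label{s-small}

In this section we compare the complexes on $X$, $M$ and $Y$. The passage from $X$ to $M$ is a weighted version of the extension method of Kohn--Rossi \cite{KR65} and Shaw \cite{Sh85}.

\subsection{From the boundary to the interior}

For a $(0,q)$-form $f$ smooth on $\ol M$, let $f_X$ be its restriction to $T^{0,1}X$. Then $(\ddbar f)_X=\ddbar_bf_X$. For a smooth dual form $\gamma$ of degree $n-q$, Stokes' formula reads
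\begin{equation}\label{e-stokes}
\int_Xf\wedge\gamma=\int_M\big(\ddbar f\wedge\gamma+(-1)^qf\wedge\ddbar\gamma\big),
\end{equation}
and the left side depends on $f$ only through $f_X$.

Let $g\in\Omega^{0,q}(X,L^k)$. There are a smooth $(0,q)$-form $\tilde g$ and a smooth dual form $g^\sharp$ of degree $n-q$ on $\ol M$ such that $\tilde g_X=g$, $\int_Xf\wedge g^\sharp=(f_X\,|\,g)$ for all $f$, and
\begin{equation}\label{e-ext}
\norm{\tilde g}+\Vert\ddbar\tilde g\Vert+\Vert g^\sharp\Vert+\Vert\ddbar g^\sharp\Vert\leq Ck\norm g_1.
\end{equation}
Indeed, define these forms algebraically along $X$, extend them by parallel transport along normal lines, and cut off within $\{\rho>-1/k\}$. There $kw-k\psi_0=O(1)$.

\begin{proposition}\label{p-XM}
Let $w=v$ or $v_0$, $1\leq q\leq n$, and $0<\mu'\leq\mu\leq1$. Suppose that at least $j\geq1$ of the eigenvalues $\lambda_{q,i}$ lie in $[\mu',\mu]$. Then, for $0<\delta\leq1$,
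\[
\mu^{-1/2}\leq C_\delta\,k^C\Lambda_k^2\,(\mu')^{-\delta}\big(1+s^M_{q,j}(w)\big).
\]
\end{proposition}

\begin{proof}
Let $E$ be spanned by $j$ of the corresponding exact eigenforms. For $g\in E$, the minimal primitive is $a=\ddbar_b^*\Box_k^{-1}g$. Both $g$ and $a$ have spectral support in $[\mu',1]$. By Lemma \ref{l-sob} with $\nu=k$,
\begin{equation}\label{e-Gamma0}
k\norm g_1\leq\Gamma_0\norm g,\qquad k\norm a_1\leq\Gamma_0\norm a,\qquad\Gamma_0=C_\delta k^C(\mu')^{-\delta/4}.
\end{equation}

We first extend $g$. For smooth dual forms $\gamma$ of degree $n-q$, put $\mathcal B(\gamma)=\int_X\tilde g\wedge\gamma$. Applying \eqref{e-stokes} to $\tilde g$ and to $\ddbar\tilde a$, we get
\[
\mathcal B(\gamma)=\int_M\big(\ddbar\tilde g\wedge\gamma+(-1)^q\tilde g\wedge\ddbar\gamma\big)=(-1)^q\int_M\ddbar\tilde a\wedge\ddbar\gamma.
\]
By density the two integrals agree for all $\gamma\in\Dom\ddbar$. The second depends only on $\ddbar\gamma$. So in the first we may replace $\gamma$ by the minimal primitive of $\ddbar\gamma$. By Lemma \ref{l-L2}, \eqref{e-ext} and \eqref{e-Gamma0}, $|\mathcal B(\gamma)|\leq C\Lambda_k\Gamma_0\norm g\,\Vert\ddbar\gamma\Vert$. Let $f=Rg\in L^2_{(0,q)}(M,L^k)$ be the form of least norm with
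\begin{equation}\label{e-weak}
(-1)^q\int_Mf\wedge\ddbar\gamma=\mathcal B(\gamma)\qquad\text{for all }\gamma.
\end{equation}
It depends linearly on $g$, and $\norm f\leq C\Lambda_k\Gamma_0\norm g$. Lemma \ref{l-dual} applies to $f-\ddbar\tilde a$, so $f$ is exact.

Let $b$ be the minimal primitive of $f$. We now take its boundary value. Let $b_i\to b$ in the graph norm, with $b_i$ smooth on $\ol M$. Put $c=\Box_k^{-1}g$, so that $a=\ddbar_b^*c$. By \eqref{e-stokes} and \eqref{e-weak},
\[
\begin{split}
((b_i)_X\,|\,a)=\int_X\ddbar b_i\wedge c^\sharp&=(-1)^q\int_M\ddbar b_i\wedge\ddbar c^\sharp\\
&\longrightarrow\mathcal B(c^\sharp)=(g\,|\,c)=\norm a^2.
\end{split}
\]
On the other hand, \eqref{e-stokes} for $b_i$ and $a^\sharp$ gives
\[
|((b_i)_X\,|\,a)|\leq C\Gamma_0\big(\norm{b_i}+\Vert\ddbar b_i\Vert\big)\norm a.
\]
Hence $[g]=\norm a\leq C\Gamma_0([f]+\norm f)$. Apply Lemma \ref{l-transfer} with $s=\mu^{-1/2}$ and $\Gamma=C\Lambda_k\Gamma_0^2$.
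\end{proof}

Since $u\leq v\leq u+\Delta$, Lemma \ref{l-L2} with $\varphi=u$ gives, for exact $f$ on $M$,
\[
[f]_{kv}\leq[f]_{ku}\leq e^{o(k)}\norm f_{ku}\leq e^{k\Delta/2+o(k)}\norm f_{kv}.
\]
That is,
\begin{equation}\label{e-upper}
\ell^M_{q,1}(v)\leq k\Delta+o(k).
\end{equation}
If $\lambda_{q,1}\leq1$, take $w=v$, $\mu=\mu'=\lambda_{q,1}$ and $\delta=\frac14$ in Proposition \ref{p-XM}. We obtain
\begin{equation}\label{e-apriori}
\lambda_{q,1}\geq e^{-Ck}.
\end{equation}
If $\lambda_{q,j}\leq1$, take $\mu'=\lambda_{q,1}$, $\mu=\lambda_{q,j}$ and $\delta$ arbitrarily small. By \eqref{e-apriori},
\begin{equation}\label{e-half}
\ell^X_{q,j}\leq\ell^M_{q,j}(v)+o(k)\qquad\text{uniformly in }j.
\end{equation}

\subsection{From the interior to the boundary}

\begin{theorem}\label{t-comp}
Put $\ell^X_{n+1,j}=0$. For $1\leq q\leq n+1$, uniformly in $j$,
\[
\ell^X_{q,j}=\ell^M_{q,j}(v)+o(k)=\ell^Y_{q,j}(\hat v)+o(k).
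\]
\end{theorem}

\begin{proof}
By \eqref{e-half} and Lemma \ref{l-cut}, it suffices to show $\ell^Y_{q,j}(\hat v)\leq\ell^X_{q,j}+o(k)$.

Suppose first that $q\leq n$. Fix $\eps>0$ and a smooth weight $\psi$ on $Y$ with $|\psi-\hat v|\leq\eps$. Suppose $\ell^Y_{q,j}(\psi)>0$. Let $E$ be spanned by the first $j$ exact eigenforms of degree $q$ of the Kodaira Laplacian of $(L^k,k\psi)$. Their eigenvalues are less than $1$. Elliptic estimates on balls of radius $k^{-1/2}$ bound the $\mathcal C^m$ norm of $f\in E$ by $C_mk^{C_m}\norm f_{k\psi}$. Also $f$ has a smooth primitive. So $g=f_X$ is smooth and exact, and $\norm g_m\leq C_me^{\eps k}\norm f_{k\psi}$ for every $m$.

Let $a$ be the minimal primitive of $g$ on $X$. By \eqref{e-apriori} it has spectral support in $[e^{-Ck},\infty)$, and $\Box_k^ma=\ddbar_b^*\Box_k^{m-1}g$. Apply Lemma \ref{l-sob} with $\nu=k$ and $\delta$ small in terms of $\eps$. It shows that $a$ is smooth and that, for large $k$,
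\[
\norm a_1\leq e^{2\eps k}\big([g]+\norm f_{k\psi}\big).
\]
The form $h=f-\ddbar\tilde a$ is smooth and closed on $\ol M$, and $h_X=0$. By \eqref{e-stokes}, Lemma \ref{l-dual} applies to it with $w=v$. So $[f]_M\leq\norm{\tilde a}+C\Lambda_k\norm h$. Now use \eqref{e-ext} and Lemma \ref{l-cut}(i), and return to the weight $\psi$. For large $k$ we obtain
\[
[f]_{Y,k\psi}\leq e^{4\eps k}\big([g]+\norm f_{k\psi}\big).
\]
By Lemma \ref{l-transfer}, $\ell^Y_{q,j}(\psi)\leq\ell^X_{q,j}+17\eps k$ for large $k$ and all $j$. Since $\eps$ is arbitrary, this settles the case $q\leq n$.

Let $q=n+1$. By duality, it suffices to prove $\norm\eta\leq e^{o(k)}\Vert\ddbar\eta\Vert$ for smooth sections $\eta$ of $K_Y\otimes L^{-k}$, with the weight $-k\hat v$. The dual form of (H) in top degree is
\[
\norm\eta_{-k\psi_0-G}\leq C\Vert\ddbar\eta\Vert_{-k\psi_0-G}\leq C\Vert\ddbar\eta\Vert.
\]
So the norm of $\eta$ over the complement of $\{\rho\leq-2\delta\}$ is at most $Ce^{C\delta k}\Vert\ddbar\eta\Vert$. By Lemma \ref{l-L2} there is $\eta'$ on $M$ with $\ddbar\eta'=\ddbar\eta$ and $\norm{\eta'}\leq\Lambda_k\Vert\ddbar\eta\Vert$. Lemma \ref{l-max}, applied to the holomorphic section $\eta-\eta'$, now gives $\norm\eta\leq C_\delta\Lambda_ke^{C\delta k}\Vert\ddbar\eta\Vert$. Since $\delta$ is arbitrary, the theorem follows.
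\end{proof}

\subsection{The first positive eigenvalue}

\begin{theorem}\label{t-gap}
The inequalities \eqref{e-gap} hold.
\end{theorem}

\begin{proof}
The first inequality follows from \eqref{e-upper} and \eqref{e-half}. For the second we construct a holomorphic section with a prescribed value at a point, by H\"ormander's Koszul complex argument \cite{Ho67}.

Fix $x\in M\setminus Z$ and $\eps>0$. Choose holomorphic functions $g_1,\ldots,g_m$ on $V$ whose only common zero in $\ol\Omega$ is $x$. Choose a holomorphic $g_0$ with $g_0(x)=1$, vanishing to such a high order at the singular points that $|g_0|^2e^{-G}$ is bounded on $M$. By (H), if $h$ is a closed $L^2$ form of positive degree on $M$ with values in $L^k$, then $g_0h$ is exact.

Let $\psi$ be a smooth weight on $\ol M$ with $|\psi-v|\leq\eps$, and use the norms of $k\psi$. Let $e$ be a holomorphic frame of $L$ near $x$ with $|e(x)|_v=1$. Let $\chi$ be a cutoff equal to $1$ near $x$, with $|e|_v^2\leq e^\eps$ on its support. We consider forms with values in $\Lambda^\bullet\mathbb C^m\otimes L^k$. Let $\iota$ be contraction with $(g_1,\ldots,g_m)$, and let $\zeta$ be exterior multiplication by $(\ol g_1,\ldots,\ol g_m)/\sum_{i\geq1}|g_i|^2$. Both act on the first factor only. So $\iota\ddbar=\ddbar\iota$ and $\iota^2=0$, and $\iota\zeta+\zeta\iota=I$ away from $x$. Put
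\[
h_0=\chi e^k,\qquad h_q=\zeta\,\ddbar h_{q-1}\quad(1\leq q\leq n+1).
\]
For $q\geq1$, $h_q$ is a smooth $(0,q)$-form vanishing near $x$, and $\iota h_q=\ddbar h_{q-1}$ by induction. Each $h_q$ is a fixed form times $e^k$, so $\norm{h_q}\leq C_\eps e^{\eps k}$.

Set $b_{n+2}=0$. For $q=n+1,\ldots,1$, let $b_q$ be the minimal solution of
\[
\ddbar b_q=g_0\big(g_0^{n+1-q}h_q-\iota b_{q+1}\big).
\]
The form in parentheses is closed. This is clear for $q=n+1$, and for $q\leq n$ it follows from $\iota\ddbar b_{q+1}=g_0^{n+1-q}\iota h_{q+1}=g_0^{n+1-q}\ddbar h_q$. So the solutions exist, and they are smooth in $M$ by elliptic regularity. The section $t=g_0^{n+1}h_0-\iota b_1$ of $L^k$ is holomorphic, $t(x)=e(x)^k$, and
\[
\norm t^2_{kv}\leq C_\eps e^{C\eps k}\exp\Big(\sum_{q=1}^{n+1}\ell^M_{q,1}(v)\Big).
\]
We have $v-u\leq C\eps$ on $\{-2\eps<\rho<0\}$. The mean value inequality and Lemma \ref{l-max} therefore give
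\[
e^{k(v-u)(x)}=|t(x)|^2_{ku}\leq C_\eps e^{\eps k}\norm t^2_{ku}\leq C_\eps e^{C\eps k}\norm t^2_{kv}.
\]
Let $k\to\infty$, using Theorem \ref{t-comp}. Then let $\eps\to0$ and take the supremum over $x$.
\end{proof}

\subsection{The number of small eigenvalues}

In dimension three, \eqref{e-count2} is not available, because $\Box_k$ is hypoelliptic in no degree. We count the small eigenvalues on $Y$ instead, by a local Morse inequality in the spirit of \cite{Be04}, adapted to the corner of $\hat v_0$ along $X$.

\begin{lemma}\label{l-morse}
Let $n=1$. There is $C_1$ such that $s^Y_{1,j}(\hat v_0)>k^{C_1}$ implies $j\leq Ck^2$.
\end{lemma}

\begin{proof}
Taking minimal primitives and approximating them in the graph norm, we find smooth orthonormal sections $a_1,\ldots,a_j$ of $L^k$ with $\Vert\ddbar a_i\Vert\leq k^{-C_1}$.

For $x\in Y$, translate and rotate one of finitely many charts to get holomorphic coordinates $(z_1,z_2)$ centered at $x$ with $\partial r/\partial z_2(x)=0$. Put
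\[
\varrho(x)=\min\big(k^{-1/2},\,c|r(x)|+k^{-1}\big),\qquad
B_x=\{\varrho(x)^{-2}|z_1|^2+k|z_2|^2<1\}.
\]
If $c$ is small, then $|r-r(x)|\leq|r(x)|+C/k$ on $B_x$. So on $B_x$ the function $k\max(r,0)$ differs by $O(1)$ from $kr$ if $r(x)\geq0$, and from $0$ otherwise. Since $B_x$ has diameter $O(k^{-1/2})$, Taylor's formula shows that $k\hat v_0$ differs by $O(1)$ from an affine function there. Hence $L^k$ has a holomorphic frame on $B_x$ whose norm lies between $C^{-1}$ and $C$.

Let $m_x(a)$ be the mean value over $B_x$ of the coefficient of $a$ in this frame. By Bessel's inequality, $\sum_i|m_x(a_i)|^2\leq C/\operatorname{vol}B_x\leq Ck\varrho(x)^{-2}$. Map $B_x$ linearly to the unit ball and average the Bochner--Martinelli formula over concentric spheres. This gives
\[
|a(x)|\leq C|m_x(a)|+k^{C_2}\int_Y\frac{|\ddbar a(y)|}{\operatorname{dist}(x,y)^3}\,dy,
\]
with $C_2$ independent of $C_1$. The integral operator is bounded on $L^2(Y)$. Since $dr\neq0$ on $\{r=0\}$, we have $\int_Y\varrho^{-2}\leq Ck$. Squaring, summing and integrating, we get $j\leq Ck^2+Cjk^{2C_2-2C_1}$. Take $C_1=C_2+1$.
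\end{proof}

\begin{proposition}\label{p-count}
For every $n\geq1$ we have $\mathcal N_k(0,k]=O(k^{n+3/2})$. There is $C$ such that, for every $\eps>0$,
\[
\limsup_{k\to\infty}\ k^{-n-2}\sum_{\ell^X_{q,j}\leq\eps k}\ell^X_{q,j}\leq C\eps.
\]
\end{proposition}

\begin{proof}
For $n\geq2$ use \eqref{e-count2}. Let $n=1$, $0<\mu\leq1$ and $j=\mathcal N_k[\mu^2,\mu]\geq1$. Apply Proposition \ref{p-XM} with $w=v_0$ and $\delta=\frac18$, and then Lemma \ref{l-cut}. Since $\Lambda_k=O(1)$, we get
\[
\mu^{-1/4}\leq k^C\big(1+s^Y_{1,j}(\hat v_0)\big).
\]
By Lemma \ref{l-morse} there is $C_0$ such that $j\leq Ck^2$ whenever $\mu\leq k^{-C_0}$. In other words, each interval $[y,2y]$ with $y\geq C_0\log k$ contains at most $Ck^2$ of the numbers $\ell^X_{1,j}$. These numbers are at most $Ck$ by \eqref{e-apriori}. Also $\mathcal N_k[k^{-C_0},k]=O(k^{5/2})$ by \eqref{e-count1}. Summing over dyadic intervals gives both assertions.
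\end{proof}

\section{The asymptotics of the CR analytic torsion}\label{s-torsion}

\subsection{Small eigenvalues on the projective model}

For a smooth weight $\psi$ on $L\to Y$, put
\[
S^Y_k(\psi)=\sum_{q=1}^{n+1}(-1)^{q-1}\sum_j\ell^Y_{q,j}(\psi).
\]
For ample $L$, the next result is in substance contained in \cite[Theorem C]{BB10} and \cite{Be11}. We give the proof because $L$ is only big and semipositive on $Y$. We use two known theorems.
\begin{itemize}
\item[(c)] Let $\Box$ be the Kodaira Laplacian of $(L^k,k\psi)$, and let $a_1,\ldots,a_{n+1}$ be the eigenvalues of $i\partial\ddbar\psi$ with respect to $\omega$. For fixed $t>0$,
\[
k^{-n-1}\operatorname{Tr}^{(q)}e^{-\frac tk\Box}(x,x)\longrightarrow
\frac1{(2\pi)^{n+1}}\prod_i\frac{a_i}{1-e^{-ta_i}}\sum_{|J|=q}e^{-t\sum_{i\in J}a_i},
\]
uniformly in $x\in Y$ and for $\psi$ in a compact smooth family \cite{Bi87}, \cite[Section 1.6]{MM}.
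\item[(d)] Let $\mathcal B_k(\psi)$ be the unit ball of $\norm{\cdot}_{k\psi}$ in $H^0(Y,L^k)$. Since $L$ is big, \cite[Theorem A]{BB10} gives, in our normalization,
\[
\log\frac{\operatorname{vol}\mathcal B_k(\psi)}{\operatorname{vol}\mathcal B_k(\psi_0)}=\frac{k^{n+2}}{(n+1)!}\,\mathcal E(P\psi,\psi_0)+o(k^{n+2}).
\]
\end{itemize}

\begin{proposition}\label{p-Y}
For every smooth weight $\psi$,
\begin{gather}
\limsup_{k\to\infty}k^{-n-1}\#\{(q,j);\ \ell^Y_{q,j}(\psi)>0\}\leq\int_Y|(dd^c\psi)^{n+1}|,\label{e-countY}\\
\lim_{k\to\infty}k^{-n-2}S^Y_k(\psi)=\frac1{(n+1)!}\,\mathcal E(P\psi,\psi).\label{e-SY}
\end{gather}
\end{proposition}

\begin{proof}
The number of eigenvalues in $[0,1]$ is at most $e^{t/k}\operatorname{Tr}e^{-\frac tk\Box}$. Letting $k\to\infty$ and then $t\to\infty$ in (c) gives \eqref{e-countY}. The same argument for the semipositive weight $\psi_0$ gives Demailly's estimate $\dim H^q(Y,L^k)=o(k^{n+1})$ for $q\geq1$. By Lemmas \ref{l-L2} and \ref{l-cut}, $\ell^Y_{q,1}(\psi_0)=o(k)$. Hence $S^Y_k(\psi_0)=o(k^{n+2})$.

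Let $E_1(y)=\int_1^\infty e^{-ty}dt/t$. Define $\tilde S_k(\psi)$ like $S^Y_k(\psi)$, with $E_1(\lambda/k)$ in place of $\log^+(1/\lambda)$. These two functions differ by at most $Ce^{-\lambda/k}\log k$. So $\tilde S_k-S^Y_k=O(k^{n+1}\log k)$ by (c).

We now vary the weight, as in the anomaly formula of \cite{BGS88}. Put $\dot\psi=\psi-\psi_0$ and $\psi_s=\psi_0+s\dot\psi$, with Laplacian $\Box_s$ and harmonic projection $\Pi_s$. The rank of $\Pi_s$ is constant. Let $\lambda=\Vert\ddbar a\Vert^2/\norm a^2$ be an analytic branch of positive eigenvalues, with coexact eigenform $a$. Then
\[
\frac d{ds}\log\lambda=k\,\frac{(\dot\psi a\,|\,a)}{\norm a^2}-k\,\frac{(\dot\psi\,\ddbar a\,|\,\ddbar a)}{\Vert\ddbar a\Vert^2}.
\]
Since $yE_1'(y)=-e^{-y}$, integrating in $s$ and summing over the branches gives
\[
\tilde S_k(\psi)-\tilde S_k(\psi_0)=-k\int_0^1\STr\big[\dot\psi\,e^{-\Box_s/k}\big]ds+k\int_0^1\STr\big[\dot\psi\,\Pi_s\big]ds.
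\]
The alternating sum of the limits in (c) is $\prod_i(a_i/2\pi)$. So, up to $o(k^{n+2})$, the first term is
\[
-\frac{k^{n+2}}{(n+1)!}\int_0^1\!\!\int_Y\dot\psi\,(dd^c\psi_s)^{n+1}\,ds=-\frac{k^{n+2}}{(n+1)!}\,\mathcal E(\psi,\psi_0).
\]
In the second term the degrees $q\geq1$ contribute $o(k^{n+2})$. In degree $0$, $k\operatorname{Tr}[\dot\psi\,\Pi_s]$ is minus the logarithmic derivative of the Gram determinant of a fixed basis of $H^0(Y,L^k)$. That is, it equals $\frac d{ds}\log\operatorname{vol}\mathcal B_k(\psi_s)$. Now (d) and the cocycle property of $\mathcal E$ give \eqref{e-SY}.
\end{proof}

\subsection{Asymptotics of the analytic torsion for $L^k$}

\begin{theorem}\label{t-torsion}
Under Assumption \ref{a-main},
\[
\lim_{k\to\infty}\frac{\theta'_{b,L^k}(0)}{k^{n+2}}=\lim_{k\to\infty}\frac{S^X_k}{k^{n+2}}=\frac{\mathcal E(\hat u,\hat v)}{(n+1)!},
\]
and this number is the right side of \eqref{e-main}.
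\end{theorem}

\begin{proof}
By Propositions \ref{p-reduce} and \ref{p-count}, $\theta'_{b,L^k}(0)=S^X_k+o(k^{n+2})$.

Write $\hat v=\psi_0+f_1-f_2$ as in Lemma \ref{l-env}. By Richberg's theorem \cite{Ri68}, there is $A_1$ such that each $f_i$ can be approximated within $\eps/2$ by a smooth $A_1\omega$-psh function $f_i^\eps$, for every $\eps>0$. Put $\psi^\eps=\psi_0+f_1^\eps-f_2^\eps$. Then $|\psi^\eps-\hat v|\leq\eps$ and
\[
\pm dd^c\psi^\eps\leq\vartheta_\eps:=dd^c\psi_0+2A_1\omega+dd^cf_1^\eps+dd^cf_2^\eps.
\]
So $\int_Y|(dd^c\psi^\eps)^{n+1}|\leq\int_Y\vartheta_\eps^{n+1}$, and the last integral does not depend on $\eps$. By \eqref{e-countY} there is $C_3$, independent of $\eps$, such that for large $k$
\[
\ell^Y_{q,j}(\psi^\eps)=0\qquad(j>C_3k^{n+1}).
\]

By Theorem \ref{t-comp}, $|\ell^X_{q,j}-\ell^Y_{q,j}(\psi^\eps)|\leq3\eps k$ for all $q,j$ when $k$ is large. So the indices $j\leq C_3k^{n+1}$ contribute at most $C\eps k^{n+2}$ to $|S^X_k-S^Y_k(\psi^\eps)|$. For the other indices $\ell^X_{q,j}\leq3\eps k$, and Proposition \ref{p-count} applies. With \eqref{e-SY}, we conclude that
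\[
\limsup_{k\to\infty}\Big|\frac{S^X_k}{k^{n+2}}-\frac{\mathcal E(P\psi^\eps,\psi^\eps)}{(n+1)!}\Big|\leq C\eps.
\]
As $\eps\to0$, $P\psi^\eps\to P\hat v=\hat u$ uniformly. Hence $\mathcal E(P\psi^\eps,\psi^\eps)\to\mathcal E(\hat u,\hat v)$.

Finally, $\hat u-\hat v$ vanishes outside $M$, and the measures in \eqref{e-energy} do not charge $Z$. The terms $q=0$ and $q=n+1$ vanish by Lemma \ref{l-env}. The remaining terms give \eqref{e-main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c-three}]
Since $(dd^cu)^2=(dd^cv)^2=0$, we have $(dd^c(u-v))^2=2\,dd^cu\wedge(-dd^cv)$. This gives the formula. The function $u-v$ is psh with zero boundary values. If it is not identically zero, then it is negative throughout $\Omega$ by the maximum principle, and its Monge--Amp\`ere measure is nonzero by the comparison principle \cite{BT82}. So the integral is positive. The assertion on the first eigenvalue is Theorem \ref{t-B} with $n=1$.
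\end{proof}

\subsection{Examples}

\begin{example}
Let $X$ be the unit sphere in $\mathbb C^{n+1}$, with coordinates $z=(z_0,z')$. Let $L$ be trivial and $\phi=|z_0|^2$. Then $u=|z_0|^2$ and $v=1-|z'|^2$. So $v-u=1-|z|^2$ and $\Delta=1$. Only the term $q=n$ of \eqref{e-main} is nonzero. The measure $dd^cu\wedge(-dd^cv)^n$ is $n!\,\pi^{-n-1}$ times Lebesgue measure, and the integral of $1-|z|^2$ over the ball is $\pi^{n+1}/(n+2)!$. Therefore
\[
\theta'_{b,L^k}(0)=(-1)^{n-1}\frac{n!}{((n+2)!)^2}\,k^{n+2}+o(k^{n+2}).
\]
On $S^3$ this says $\log\det{}'\Box^{(0)}_{b,L^k}\sim-k^3/36$, and the first positive eigenvalue is $e^{-k+o(k)}$.
\end{example}

\begin{example}\label{x-liouville}
Let $H$ be a positive line bundle with translation invariant curvature on a flat elliptic curve, and let $X$ be the unit circle bundle of $H^{-1}$ with the induced metric. It is strongly pseudoconvex and embeddable. Let $L$ be the pull-back of a flat unitary line bundle $L_0$ of infinite order. The Kohn--Rossi complex of $L^k$ is the direct sum of the Dolbeault complexes of $H^m\otimes L_0^k$, $m\in\mathbb Z$. For $m\neq0$ this bundle is a translate of $H^m$, so its spectrum does not depend on $k$. The term $m=0$ is given by the theta function formula of \cite{RS73}. With the distance taken in the Jacobian, we get
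\[
\theta'_{b,L^k}(0)=-2\log\operatorname{dist}(L_0^k,\mathcal O)+O(1).
\]
This is bounded along a subsequence. If $L_0$ is approximated sufficiently well by torsion points, it exceeds any prescribed function of $k$ along another subsequence. So no analogue of Theorem \ref{t-A} holds for all CR line bundles.
\end{example}

\begin{thebibliography}{BdM75}

\bibitem[BT76]{BT76} E.~Bedford and B.~A.~Taylor, \emph{The Dirichlet problem for a complex Monge--Amp\`ere equation}, Invent. Math. \textbf{37} (1976).

\bibitem[BT82]{BT82} E.~Bedford and B.~A.~Taylor, \emph{A new capacity for plurisubharmonic functions}, Acta Math. \textbf{149} (1982).

\bibitem[Be04]{Be04} R.~Berman, \emph{Bergman kernels and local holomorphic Morse inequalities}, Math. Z. \textbf{248} (2004).

\bibitem[Be11]{Be11} R.~Berman, \emph{Tunneling, the Quillen metric and analytic torsion for high powers of a holomorphic line bundle}, arXiv:1106.2965.

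\bibitem[BB10]{BB10} R.~Berman and S.~Boucksom, \emph{Growth of balls of holomorphic sections and energy at equilibrium}, Invent. Math. \textbf{181} (2010).

\bibitem[Bi87]{Bi87} J.-M.~Bismut, \emph{Demailly's asymptotic Morse inequalities: a heat equation proof}, J. Funct. Anal. \textbf{72} (1987).

\bibitem[BGS88]{BGS88} J.-M.~Bismut, H.~Gillet and C.~Soul\'e, \emph{Analytic torsion and holomorphic determinant bundles I--III}, Comm. Math. Phys. \textbf{115} (1988).

\bibitem[BV89]{BV89} J.-M.~Bismut and E.~Vasserot, \emph{The asymptotics of the Ray--Singer analytic torsion associated with high powers of a positive line bundle}, Comm. Math. Phys. \textbf{125} (1989).

\bibitem[BdM75]{BdM75} L.~Boutet de Monvel, \emph{Int\'egration des \'equations de Cauchy--Riemann induites formelles}, S\'eminaire Goulaouic--Lions--Schwartz 1974--1975, Exp.~9.

\bibitem[Ch73]{Ch73} P.~Chernoff, \emph{Essential self-adjointness of powers of generators of hyperbolic equations}, J. Funct. Anal. \textbf{12} (1973).

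\bibitem[CGZ13]{CGZ13} D.~Coman, V.~Guedj and A.~Zeriahi, \emph{Extension of plurisubharmonic functions with growth control}, J. Reine Angew. Math. \textbf{676} (2013).

\bibitem[De82]{De82} J.-P.~Demailly, \emph{Estimations $L^2$ pour l'op\'erateur $\ddbar$ d'un fibr\'e vectoriel holomorphe semi-positif au-dessus d'une vari\'et\'e k\"ahl\'erienne compl\`ete}, Ann. Sci. \'Ecole Norm. Sup. \textbf{15} (1982).

\bibitem[De85]{De85} J.-P.~Demailly, \emph{Mesures de Monge--Amp\`ere et caract\'erisation g\'eom\'etrique des vari\'et\'es alg\'ebriques affines}, M\'em. Soc. Math. France \textbf{19} (1985).

\bibitem[DLS94]{DLS94} J.-P.~Demailly, L.~Lempert and B.~Shiffman, \emph{Algebraic approximations of holomorphic maps from Stein domains to projective manifolds}, Duke Math. J. \textbf{76} (1994).

\bibitem[Fi18]{Fi18} S.~Finski, \emph{On the full asymptotics of analytic torsion}, J. Funct. Anal. \textbf{275} (2018).

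\bibitem[FK72]{FK72} G.~B.~Folland and J.~J.~Kohn, \emph{The Neumann problem for the Cauchy--Riemann complex}, Ann. of Math. Studies 75, Princeton, 1972.

\bibitem[GR70]{GR70} H.~Grauert and O.~Riemenschneider, \emph{Verschwindungss\"atze f\"ur analytische Kohomologiegruppen auf komplexen R\"aumen}, Invent. Math. \textbf{11} (1970).

\bibitem[HL75]{HL75} F.~R.~Harvey and H.~B.~Lawson, \emph{On boundaries of complex analytic varieties I}, Ann. of Math. \textbf{102} (1975).

\bibitem[He86]{He86} D.~Heunemann, \emph{Extension of the complex structure from Stein manifolds with strictly pseudoconvex boundary}, Math. Nachr. \textbf{128} (1986).

\bibitem[HSV]{HSV} M.~Hitrik, J.~Sj\"ostrand and M.~Vogel, \emph{Weyl laws for exponentially small singular values of the $\ddbar$ operator}, arXiv:2505.07292.

\bibitem[Ho65]{Ho65} L.~H\"ormander, \emph{$L^2$ estimates and existence theorems for the $\ddbar$ operator}, Acta Math. \textbf{113} (1965).

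\bibitem[Ho67]{Ho67} L.~H\"ormander, \emph{Generators for some rings of analytic functions}, Bull. Amer. Math. Soc. \textbf{73} (1967).

\bibitem[Hs18]{Hs18} C.-Y.~Hsiao, \emph{Szeg\H{o} kernel asymptotics for high power of CR line bundles and Kodaira embedding theorems on CR manifolds}, Mem. Amer. Math. Soc. \textbf{254} (2018).

\bibitem[HH]{HH} C.-Y.~Hsiao and R.-T.~Huang, \emph{The asymptotics of the analytic torsion on CR manifolds with $S^1$ action}, arXiv:1605.07507.

\bibitem[HHS]{HHS} C.-Y.~Hsiao, R.-T.~Huang and G.~Shao, \emph{Heat kernel asymptotics and analytic torsion on non-degenerate CR manifolds}, arXiv:2509.19167.

\bibitem[HM12]{HM12} C.-Y.~Hsiao and G.~Marinescu, \emph{Szeg\H{o} kernel asymptotics and Morse inequalities on CR manifolds}, Math. Z. \textbf{271} (2012).

\bibitem[Ko85]{Ko85} J.~J.~Kohn, \emph{Estimates for $\ddbar_b$ on pseudoconvex CR manifolds}, Proc. Sympos. Pure Math. \textbf{43} (1985).

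\bibitem[Ko86]{Ko86} J.~J.~Kohn, \emph{The range of the tangential Cauchy--Riemann operator}, Duke Math. J. \textbf{53} (1986).

\bibitem[KR65]{KR65} J.~J.~Kohn and H.~Rossi, \emph{On the extension of holomorphic functions from the boundary of a complex manifold}, Ann. of Math. \textbf{81} (1965).

\bibitem[Le95]{Le95} L.~Lempert, \emph{Algebraic approximations in analytic geometry}, Invent. Math. \textbf{121} (1995).

\bibitem[MM]{MM} X.~Ma and G.~Marinescu, \emph{Holomorphic Morse inequalities and Bergman kernels}, Progress in Math. 254, Birkh\"auser, 2007.

\bibitem[Oh84]{Oh84} T.~Ohsawa, \emph{Global realization of strongly pseudoconvex CR manifolds}, Publ. Res. Inst. Math. Sci. \textbf{20} (1984).

\bibitem[RS73]{RS73} D.~B.~Ray and I.~M.~Singer, \emph{Analytic torsion for complex manifolds}, Ann. of Math. \textbf{98} (1973).

\bibitem[Ri68]{Ri68} R.~Richberg, \emph{Stetige streng pseudokonvexe Funktionen}, Math. Ann. \textbf{175} (1968).

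\bibitem[Sh85]{Sh85} M.-C.~Shaw, \emph{$L^2$-estimates and existence theorems for the tangential Cauchy--Riemann complex}, Invent. Math. \textbf{82} (1985).

\bibitem[Si76]{Si76} Y.-T.~Siu, \emph{Every Stein subvariety admits a Stein neighborhood}, Invent. Math. \textbf{38} (1976).

\end{thebibliography}

\end{document}
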